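\documentclass[12pt]{article}
\title{Stratifications and trees in $P$-minimal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pat}{\operatorname{pat}}

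\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\begin{document}

\maketitle

\begin{abstract}
  We prove that definable sets in $P$-minimal expansions of $p$-adic
  fields are isometrically trivial outside a locus of the expected
  dimension.  When there are definable Skolem functions, this yields
  t-stratifications for every prime $p$.  We also show that within a
  definable family, the isometry type of a set is determined by
  finitely many definable invariants in the value group.  From these
  results we deduce Halupczok's conjecture on the trees of definable
  subsets of $\Zz_p^d$, for all $p$ and in all $P$-minimal expansions.
  As a consequence, every compact set definable in a $P$-minimal
  expansion of $\Qq_p$ is isometric to a semialgebraic set.
\end{abstract}

\section{Introduction}
Much of the usefulness of o-minimality comes from three regularity
theorems.  Definable functions are generically differentiable
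\cite[Chapter~7]{tame}, definable sets have Whitney stratifications
\cite{loi}, and definable families are piecewise topologically trivial
\cite{hardt}, \cite[Chapter~9]{tame}.  The first theorem describes a
definable object near a typical point.  The other two describe it
everywhere.

The $p$-adic counterpart of o-minimality is due to Haskell and
Macpherson \cite{HM}.  Let $K$ be a finite extension of $\Qq_p$, with
valuation ring $\Oo$.  An expansion of the field $K$ is
\emph{$P$-minimal} if every definable subset of the line is
semialgebraic, in every elementarily equivalent structure.  The pure
field and the subanalytic structure \cite{DHM} are the basic examples.
Generic differentiability was proved for these expansions by Kuijpers
and Leenknegt \cite{KL}, and for arbitrary $P$-minimal theories by
Johnson \cite{johnson}.  This paper is about the other two regularity
theorems.

Over $K$, topological triviality says very little, because all
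non-empty compact subsets of $K^d$ without isolated points are
homeomorphic.  The meaningful question concerns isometries.  For
$X \subseteq \Oo^d$, let $\Tt(X)$ be the rooted tree whose nodes at
depth $n$ are the balls of radius $n$ meeting $X$.  Two closed sets are
isometric exactly when their trees are isomorphic.  For semialgebraic
$X$, Denef \cite{denef} proved that the generating series counting the
nodes at each depth is rational.  Halupczok \cite{trees} then proposed a
description of the trees themselves, in terms of a combinatorial notion
of \emph{level}.  Roughly, a tree of level $0$ branches only finitely
often.  A tree of level $e$ consists of finitely many paths with side
branches attached.  After a bounded number of steps, each side branch
splits into trees $\Tt(\Oo) \times \Tt'$, where $\Tt'$ has level $e-1$
and varies piecewise linearly with the point of attachment.  (See
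Definition~\ref{level}.)

\begin{conjecture}[{Halupczok \cite[Conjecture~1.1]{trees}}] \label{conj}
  If $X \subseteq \Zz_p^d$ is semialgebraic, then $\Tt(X)$ is a tree of
  level $\dim(X)$.
\end{conjecture}

Halupczok proved this when $\dim(X) \le 1$, when $d \le 2$, and under
smoothness assumptions \cite{trees}.  He later introduced
\emph{t-stratifications}, an isometric form of Whitney stratifications,
and constructed them in residue characteristic $0$ \cite{tstrat}.  This
gives Conjecture~\ref{conj} for the set defined by a fixed formula, once
$p$ is large in terms of the formula.  The theory of t-stratifications
has been extended to Hensel minimal fields \cite{CHR} and made canonical
\cite{BH}, again in residue characteristic $0$.  Over a fixed $p$-adic
field, Cluckers, Comte, and Loeser \cite{CCL} construct stratifications
of subanalytic sets with regularity conditions on tangent spaces, but
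these do not come with isometric trivializations.  As far as we know,
Conjecture~\ref{conj} has remained open for each individual prime.

\subsection{Statement of results}
Fix a $P$-minimal expansion of $K$.  Let $v$ be the valuation,
$\Gamma = \Zz$ the value group, and $q$ the size of the residue field.
We prove Conjecture~\ref{conj} in this generality.

\begin{theorem}[Theorem~\ref{tree-main}] \label{intro-tree}
  If $X \subseteq \Oo^d$ is definable, then $\Tt(X)$ is a tree of level
  at most $\dim(X)$.
\end{theorem}

Halupczok showed that over $\Qq_p$, every leafless tree of finite level
comes from a semialgebraic set.  So $P$-minimality, which is a condition
on subsets of the line, forces definable sets in all dimensions to be
metrically semialgebraic:

\begin{corollary}[Corollary~\ref{semialg}] \label{intro-semialg}
  Every compact set definable in a $P$-minimal expansion of $\Qq_p$ is
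  isometric to a semialgebraic set.
\end{corollary}

Theorem~\ref{intro-tree} comes from a stratification theorem.  We use
the language of \cite{tstrat}.  A \emph{risometry} between two balls of
the same radius is a bijection $\phi$ such that
\begin{equation*}
  v\bigl(\phi(x) - \phi(y) - (x - y)\bigr) > v(x-y) \quad \text{for } x \ne y.
\end{equation*}
Risometries are isometries.  A tuple $\Xx = (X_1,\ldots,X_r)$ of subsets
of $K^d$ is \emph{$e$-trivial} on a ball $B$ if there are an
$e$-dimensional linear subspace $V$ and a risometry $\phi : B \to B$
such that each $\phi(X_j \cap B)$ is the intersection of $B$ with a
union of cosets of $V$.  A ball is \emph{$m$-far} from a set $S$ if it
is still disjoint from $S$ after being enlarged by $m$ steps.

\begin{theorem}[Section~\ref{sec-strat}] \label{intro-strat}
  Let $\Xx$ be a finite tuple of definable subsets of $K^d$.
  \begin{enumerate}
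  \item There are $m \in \Nn$ and a finite set $S$ such that $\Xx$ is
    $1$-trivial on every ball that is $m$-far from $S$.
  \item For $1 \le e \le d$, the tuple $\Xx$ is $e$-trivial on all but
    $O(q^{(e-1)n})$ of the balls of radius $n$ in $\Oo^d$.
  \item Suppose there are definable Skolem functions.  Then there are
    $m \in \Nn$ and closed definable sets
    $S_0 \subseteq \cdots \subseteq S_{d-1} \subseteq K^d$ with
    $\dim(S_e) \le e$, such that for $1 \le e \le d$, the tuple
    $(\Xx,S_0,\ldots,S_{d-1})$ is $e$-trivial on every ball that is
    $m$-far from $S_{e-1}$.
  \end{enumerate}
\end{theorem}

Part (3) applies to semialgebraic and subanalytic sets
\cite{skolem,DvdD}, and it is the mixed characteristic form of the
existence of t-stratifications.  The constant $m$ cannot be omitted.
For example, the ball $4^n(1+2\Zz_2)$ contains both squares and
non-squares, and for large $n$ it avoids any given finite set.

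Underneath both theorems is an isometric analogue of Hardt triviality.

\begin{theorem}[Corollary~\ref{hardt}] \label{intro-hardt}
  Let $\{X_b\}_{b \in Z}$ be a definable family of subsets of $\Oo^d$.
  There is a definable map $\lambda : Z \to \Gamma^N$ such that whenever
  $\lambda(b) = \lambda(b')$, some risometry of $\Oo^d$ carries $X_b$
  onto $X_{b'}$.
\end{theorem}

\subsection{Limits of the results}
Unlike \cite{johnson}, we work over $K$ itself, rather than over an
arbitrary model of a $P$-minimal theory.  The proofs use Haar measure
and completeness.  All constants are uniform in definable families, but
we do not claim that the risometries are definable.  Skolem functions
are used only to choose the strata in Theorem~\ref{intro-strat}(3).
Without them, the role of the strata is played by definable sets of
balls (Proposition~\ref{locus}).

\subsection{The proof of Theorem~\ref{intro-hardt}}
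In residue characteristic $0$, Halupczok obtains a statement like
Theorem~\ref{intro-hardt} from t-stratifications, and builds these using
a multivariable Jacobian property \cite{tstrat}.  We go in the opposite
direction, and derivatives never appear.

We label each ball with a tuple of integers, and try to arrange that
balls with equal labels are risometric.  Any labelling can be improved
by recording, for each ball, all the sequences of local patterns that
are seen along its branches.  This is similar to color refinement in
graph isomorphism testing.  The new labels are again tuples of integers,
by Cluckers' theorem on the value group \cite{cluckers}.

The problem is to show that boundedly many rounds are enough.  Suppose
the labelling already works outside a set of balls of dimension $e$.  At
a ball in this set, the local pattern has at most $q^e$ symmetries.  The
next round can fail only where one of these symmetries is lost, hence
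only at balls with \emph{fewer} than $q^e$ symmetries.
Proposition~\ref{symmetry}, our substitute for the Jacobian property,
shows that such balls form a set of dimension less than $e$.  So $d+1$
rounds suffice.

\subsection{Conventions}
Definable sets may use parameters, and may involve the sort $\Gamma$ and
the sort of balls.  Let $\pi$ be a uniformizer, $v(\pi) = 1$, and let
$k$ be the residue field.  For a vector $x$, put $v(x) = \min_j v(x_j)$.
If $L \subseteq K^d$ is a linear subspace, then $\bar L \subseteq k^d$
is the reduction of $L \cap \Oo^d$.  It has the same dimension as $L$.

The ball of \emph{radius} $n$ around $a \in K^d$ is
$B_n(a) = a + \pi^n\Oo^d$.  As in \cite{johnson}, we speak of parents,
children, ancestors, and descendants of balls.  A descendant of $B_n(a)$
has \emph{depth} $m$ if its radius is $n+m$, and the \emph{$m$th
ancestor} of $B_n(a)$ is $B_{n-m}(a)$.  A ball is \emph{$m$-near} $S$ if
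its $m$th ancestor meets $S$, and \emph{$m$-far} from $S$ otherwise.  A
set is \emph{constant} on a ball if it contains the ball or is disjoint
from it.  The group $k^d$ acts simply transitively on the children of a
ball of radius $i$, with $u$ acting as translation by $\pi^i u$.

For fixed $w \ge 1$, the group $\pi^\Zz(1+\pi^w\Oo)$ has finite index in
$K^\times$.  It is therefore a finite union of cosets of the group of
$l$th powers for some $l$, and is definable.  So we may use $\pi^i$ in
definitions, with $i$ a variable, provided that it only matters modulo
$\pi^{i+w}$.

\emph{Every statement about definable objects applies to definable
families.}  Constants then depend only on the family, and anything
asserted to be definable is definable uniformly in the parameter.  We
usually hide the parameter.  We often enlarge a family by treating a
radius, a depth, or a change of coordinates as a further parameter.  The
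constants for the enlarged family do not depend on these choices.

\section{Tools}
We need three known facts about $P$-minimality.

\begin{fact} \label{one-var}
  Let $Y \subseteq K$ be definable.  There are constants $m, N$ and a
  set $S$ of at most $N$ points such that $Y$ is constant on every ball
  that is $m$-far from $S$.  In particular, $Y$ is non-constant on at
  most $Nq^m$ balls of any given radius.
\end{fact}

This is one-variable cell decomposition, as stated in
\cite[Fact~4.1]{johnson}.  Take $S$ to be the set of centers of the
cells, and use compactness for the uniformity.

\begin{fact}[{\cite[Theorem~6]{cluckers}}] \label{presburger}
  In any model of a $P$-minimal theory, every definable subset of a
  power of the value group is definable in Presburger arithmetic.
\end{fact}

Fix a definable well-ordering of each $\Gamma^N$, say by maximum norm
and then lexicographically.  The word ``least'' refers to this order.
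By Fact~\ref{presburger} and compactness, a definable family
$\{Y_b\}$ of subsets of $\Gamma^N$ consists of instances of a single
Presburger formula.  Sending $b$ to the least parameter that defines
$Y_b$, we get a definable \emph{code} in some $\Gamma^{N'}$, and two
sets have the same code if and only if they are equal.  So definable
subsets of $\Gamma^N$, and definable functions between such sets, can be
treated as tuples from $\Gamma$.  The same goes for elements of any
fixed finite set.

\begin{fact}[{\cite[\S6]{HM}, \cite{CDL}}] \label{dimension}
  Dimension is definable in families and additive along definable maps
  with fibers of constant dimension.  If $X \subseteq K^d$ is definable
  and non-empty, then $\dim(\overline X \setminus X) < \dim(X)$.
\end{fact}

Iterating $X \mapsto \overline X \setminus X$, we see that every
definable set is a boolean combination of closed definable sets,
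uniformly in families.  In particular, definable sets are measurable.

The one-variable case of the next lemma uses a trick from the proof of
\cite[Fact~2.3]{johnson}.

\begin{lemma} \label{constant}
  Let $f : K^d \to \Gamma^N$ be definable.  There is $m$ such that every
  ball has a descendant of depth $m$ on which $f$ is constant.
\end{lemma}
\begin{proof}
  To \emph{shrink} a ball means to replace it with a descendant of
  bounded depth.  First suppose $d = 1$.  We may treat the coordinates
  of $f$ one after another, so assume $N = 1$.  By Fact~\ref{one-var},
  any ball can be shrunk until a given definable set is constant on it.
  By Fact~\ref{presburger} and quantifier elimination, there are $r,l$
  such that for every ball $B$, the set $f(B)$ is a union of at most $r$
  arithmetic progressions, finite or infinite, of difference $l$.
  Shrink $B$ until $f$ is constant modulo $2l$.  Now each progression is
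  a singleton, so $f$ has at most $r$ non-empty fibers on $B$.  Shrink
  $B$ until each of them is constant.

  For $d > 1$, write the ball as $B' \times B''$ with $B'' \subseteq K$.
  Let $m_1$ work for the family of functions $f(x,-)$, and enumerate the
  descendants of $B''$ of depth $m_1$.  For $x \in B'$, let $g(x)$
  record the first of these on which $f(x,-)$ is constant, together with
  the constant value.  By induction, we can shrink $B'$ until $g$ is
  constant.
\end{proof}

\begin{lemma} \label{measure}
  Let $Y \subseteq \Oo^e$ be definable.  There is a constant $M$ such
  that for every $n \ge 0$, the balls of radius $n$ on which $Y$ is
  non-constant have total measure at most $Mq^{-n}$.
\end{lemma}
\begin{proof}
  Let $Y_j$ be the set of $y$ such that
  $y + \pi^n(\Oo^j \times \{0\}) \subseteq Y$.  Then $Y_0 = Y$, and
  $Y_e$ is the union of the balls of radius $n$ contained in $Y$.  On
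  any line parallel to the $j$th axis, $Y_{j-1} \setminus Y_j$ lies in
  the balls of radius $n$ on which $Y_{j-1}$ is non-constant.  There are
  boundedly many of these, by Fact~\ref{one-var}.  By Fubini,
  $Y_{j-1} \setminus Y_j$ has measure $O(q^{-n})$, and therefore so does
  $Y \setminus Y_e$.  Now repeat the argument for $\Oo^e \setminus Y$.
\end{proof}

\begin{lemma} \label{module}
  Let $A$ be a definable additive subgroup of $K^d$.  There is a
  constant $c \ge 0$ such that $aA \subseteq A$ for all
  $a \in \pi^c\Oo$.
\end{lemma}
\begin{proof}
  The set $R = \{a \in K : aA \subseteq A\}$ is a definable ring
  containing $\Zz$.  By Fact~\ref{one-var}, it is non-constant on at
  most $N'$ balls of each radius, for some constant $N'$.  Take $c$ so
  large that $\Zz$ meets more than $N'$ balls of radius $c$.  Then $R$
  contains one of these balls, and so it contains $\pi^c\Oo$.
\end{proof}

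\section{Trees of balls}
\begin{definition}
  A \emph{tree of balls} is a set of balls in $K^d$ that is closed under
  taking ancestors.  If $D$ is a set of balls, then $D^\uparrow$ is the
  smallest tree of balls containing $D$.

  Let $L \subseteq K^d$ be a linear subspace.  An \emph{$L$-disc of
  depth $w$} is a set of balls of the form
  \begin{equation*}
    \{B_{i+w}(a + h) : h \in L \cap \pi^i\Oo^d\}, \qquad a \in K^d,\ i \in \Gamma.
  \end{equation*}
  A definable tree of balls has \emph{dimension $\le e$} if for some
  constant $w$, it contains no $L$-disc of depth $w$ with
  $\dim(L) = e+1$.
\end{definition}

For a family of trees, one $w$ must work for every member.  A tree that
contains an $L$-disc of depth $w$ also contains $L$-discs of all smaller
depths.  Every tree has dimension $\le d$, and only the empty tree has
dimension $\le -1$.

A \emph{labelling} is a definable function from the set of balls to some
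$\Gamma^N$.  For a labelling $\nu$ and a ball $B$, let $\Sym_\nu(B)$ be
the subgroup of $k^d$ that preserves the labels of the children of $B$.

\subsection{From discs to symmetries}
The following lemma is a weak form of Lipschitz selection.  It does not
need Skolem functions.

\begin{lemma} \label{selection}
  Let $E \subseteq \Oo^e \times \Oo^r$ be definable, and suppose the
  fiber $E_y$ is non-empty for every $y \in \Oo^e$.  There is a constant
  $c$ with the following property.  For every $n \ge 0$, there are a
  ball $B \subseteq \Oo^e$ of radius $n + c$ and a ball
  $C \subseteq \Oo^r$ of radius $n$ such that $C$ meets $E_y$ for all
  $y \in B$.
\end{lemma}
\begin{proof}
  We use induction on $r$, the case $r = 0$ being trivial.  Treat $n$ as
  a parameter, and replace $E_y$ with $E_y + \pi^n\Oo^r$.  Let
  $E_y^j \subseteq \Oo$ be the $j$th coordinate projection of $E_y$.
  Let $\rho(y) \in [0,n]$ be the least radius of a ball contained in one
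  of the sets $E_y^j$.  Using Lemma~\ref{constant}, restrict $y$ to a
  ball of bounded radius and rescale.  After permuting coordinates, we
  may then assume that $\rho(y)$ is a constant $\rho$, and that every
  $E_y^1$ contains a ball of radius $\rho$.  No $E_y^j$ contains a ball
  of radius $\rho - 1$.  So by Fact~\ref{one-var}, each $E_y^j$ meets at
  most $N$ balls of radius $\rho$, for some constant $N$.

  For each of the $q^\rho$ balls $U \subseteq \Oo$ of radius $\rho$,
  consider the $r+1$ sets
  \begin{equation*}
    \{y : U \subseteq E_y^1\}, \qquad
    \{y : U \cap E_y^j \ne \varnothing\} \quad (1 \le j \le r).
  \end{equation*}
  By Lemma~\ref{measure}, the balls of radius $\rho + c_1$ on which one
  of these sets is non-constant have total measure at most
  $(r+1)q^\rho \cdot Mq^{-\rho-c_1}$.  This is less than 1 for a
  suitable constant $c_1$.  So all the sets are constant on some ball
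  $B_1 \subseteq \Oo^e$ of radius $\rho + c_1$.

  It follows that some point $a$ lies in $E_y^1$ for all $y \in B_1$.
  Moreover, the non-empty sets
  \begin{equation*}
    E'_y = \{z \in \Oo^{r-1} : (a,z) \in E_y\}, \qquad y \in B_1,
  \end{equation*}
  all lie in one union of at most $N^{r-1}$ balls of radius $\rho$.  By
  Lemma~\ref{constant}, one of these balls $C_2$ meets $E'_y$ for every
  $y$ in some ball $B_2 \subseteq B_1$ of radius $\rho + c_2$, where
  $c_2$ is a constant.  Rescale $B_2$ and $C_2$ to unit balls, and apply
  the inductive hypothesis with $n - \rho$ in place of $n$.  We get a
  ball $B \subseteq B_2$ of radius $n + c_2 + c_3$, with $c_3$ a
  constant, and a ball $C' \subseteq C_2$ of radius $n$ that meets
  $E'_y$ for all $y \in B$.  Take $C = B_n(a) \times C'$.
\end{proof}

The next proposition is the main technical point.  If a set of balls,
seen from far away, follows a direction $L$, then one of the balls is
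symmetric in that direction, however small the balls may be.

\begin{proposition} \label{symmetry}
  Let $D$ be a definable set of balls and $\nu$ a labelling.  There is a
  constant $w$ such that whenever $D^\uparrow$ contains an $L$-disc of
  depth $w$, some $B \in D$ satisfies $\bar L \subseteq \Sym_\nu(B)$.
\end{proposition}
\begin{proof}
  Treat $w$ as a parameter, so that the constants $m_1, m_2, c$ below do
  not depend on it.  Suppose $D^\uparrow$ contains an $L$-disc of depth
  $w$.  Apply a translation, a scaling, and an element of
  $\mathrm{GL}_d(\Oo)$.  We may then assume that $L = K^e \times \{0\}$
  and that the disc consists of the balls of radius $w$ in
  \begin{equation*}
    U = \Oo^e \times \pi^w\Oo^{d-e}.
  \end{equation*}
  Each of these balls contains a member of $D$.

  For $y \in \Oo^e$, let $n(y)$ be the least $n \ge w$ such that
  $B_n(y,z) \in D$ for some $(y,z) \in U$, or $\infty$ if there is none.
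  By Lemma~\ref{constant}, $n(y)$ has a constant value $n$ on some ball
  of radius $m_1$.  If $w \ge m_1$, then $n$ is finite.

  For $(y,z) \in U$ with $B_n(y,z) \in D$, let $\theta(y,z)$ be the
  function
  \begin{equation*}
    u \mapsto \nu\bigl(B_{n+1}((y,z) + \pi^n u)\bigr), \qquad u \in k^d.
  \end{equation*}
  This is a tuple from $\Gamma$.  By Lemma~\ref{constant} again, the
  least value of $\theta(y,-)$ is a constant $\theta_0$ for $y$ in some
  smaller ball $B'$ of radius $m_2$.  Let
  \begin{equation*}
    E = \{(y,z) \in U : y \in B',\ B_n(y,z) \in D,\ \theta(y,z) = \theta_0\}.
  \end{equation*}
  For $y \in B'$, the fiber $E_y$ is a non-empty union of balls of
  radius $n+1$.

  Rescale $B'$ and $\pi^w\Oo^{d-e}$ to unit balls, and apply
  Lemma~\ref{selection} with $n+1-w$ in place of $n$.  In the original
  coordinates, we get a point $z$ and a ball $B'' \subseteq B'$ of
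  radius
  \begin{equation*}
    m_2 + (n+1-w) + c
  \end{equation*}
  such that $B'' \times \{z\} \subseteq E$.  If $w \ge m_2 + c + 1$,
  then this radius is at most $n$.  For $y \in B''$, we then have
  $\theta(y + \pi^n u,z) = \theta(y,z)$ for all $u \in \Oo^e$.  This
  says that $\bar L \subseteq \Sym_\nu(B_n(y,z))$.
\end{proof}

\subsection{Patterns} \label{sec-patterns}
Fix a labelling $\lambda$ and an integer $w \ge 1$.  For $x \in K^d$ and
$i \in \Gamma$, the \emph{pattern} $\pat_i(x)$ is the function
\begin{equation*}
  u \mapsto \lambda\bigl(B_{i+w}(x + \pi^i u)\bigr), \qquad u \in (\Oo/\pi^w\Oo)^d.
\end{equation*}
Let $B$ be a ball of radius $i$.  Let $A(B)$ be the group of
$h \in \pi^i\Oo^d$ such that translation by $h$ preserves the labels of
the descendants of $B$ of depth $w$.  Let $\bar A(B) \subseteq k^d$ be
the reduction of $\pi^{-i}A(B)$.  For $x,x' \in B$,
\begin{equation} \label{same-pattern}
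  \pat_i(x) = \pat_i(x') \iff x - x' \in A(B).
\end{equation}
Define a new labelling $\sigma$ by setting
\begin{equation*}
  \sigma(C) = \{\pat_i(x) : x \in C\} \quad \text{for $C$ of radius $i+1$}.
\end{equation*}
By (\ref{same-pattern}), two children of $B$ have the same $\sigma$-label
exactly when they differ by an element of $\bar A(B)$.  In particular,
$\Sym_\sigma(B) = \bar A(B)$.

Given a tree of balls $T$, say that a ball is \emph{deep} if it has a
descendant of depth $w$ in $T$.  The deep balls form a tree, and the
$w$th ancestor of any ball in $T$ is deep.

\begin{lemma} \label{few}
  Let $T$ be a definable tree of balls of dimension $\le e$.  Let
  $\lambda$ be a labelling that records which balls are in $T$.  We can
  choose $w$ so that for every deep ball $B$, the $k$-span of
  $\bar A(B)$ has dimension at most $e$.
\end{lemma}
\begin{proof}
  The groups $A(B)$ form a definable family, even when $w$ is allowed to
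  vary.  Let $c$ be the constant given for this family by
  Lemma~\ref{module}.  Let $w_0 \ge 1$ witness that $T$ has dimension
  $\le e$, and put $w = w_0 + c$.

  Let $B$ have radius $i$, and suppose $x \in B$ and
  $B_{i+w}(x) \in T$.  Suppose there are $a_0,\ldots,a_e \in A(B)$ such
  that the vectors $\pi^{-i}a_j$ are independent modulo $\pi$.  If $L$
  is their $K$-span, then
  \begin{equation*}
    L \cap \pi^{i+c}\Oo^d = \sum_j \pi^c\Oo a_j \subseteq A(B).
  \end{equation*}
  So $B_{i+w}(x+h) \in T$ for all $h \in L \cap \pi^{i+c}\Oo^d$.  These
  balls form an $L$-disc of depth $w_0$, a contradiction.
\end{proof}

\subsection{The size of a tree}
We now compare the dimension of a tree of balls with ordinary dimension.

\begin{lemma} \label{dim-zero}
  Let $T$ be a definable tree of balls of dimension $\le 0$.  There are
  constants $m,N$ and a set $S$ of at most $N$ points such that every
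  ball in $T$ is $m$-near $S$.
\end{lemma}
\begin{proof}
  First suppose $d = 1$.  Take $w \ge 1$ such that no ball has all of
  its descendants of depth $w$ in $T$.  A \emph{hole} is a ball outside
  $T$ whose parent is in $T$.  Holes are pairwise disjoint, and every
  ball in $T$ contains a hole at some depth between $1$ and $w$.  For
  each residue class $j$ modulo $w+1$, let $U_j$ be the union of the
  holes with radius in $j$.

  Let $H$ be a hole of radius $n \in j$.  Its $(w+1)$th ancestor is in
  $T$, so it contains a hole with radius in $[n-w,n-1]$.  Therefore
  $U_j$ is non-constant on this ancestor.  Applying Fact~\ref{one-var}
  to the sets $U_j$, we find $m$ and $S$ such that every hole is
  $m$-near $S$.  Every ball in $T$ contains a hole, so it is $m$-near
  $S$ as well.

  Now let $d$ be arbitrary.  Apply Lemma~\ref{few} to the indicator
  function of $T$, and let $T^\circ$ be the tree of deep balls.  It
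  suffices to prove the lemma for $T^\circ$.  The children of a ball in
  $T^\circ$ have distinct $\sigma$-labels.  For $B \in T^\circ$, let
  $\tau(B)$ be the code of the function that sends each $i$ to the
  $\sigma$-label of the ancestor of $B$ of radius $i$.  Two distinct
  balls of the same radius have ancestors that are distinct children of
  one ball.  So $\tau$ is injective on $T^\circ$.

  Let $T'$ be the projection of $T^\circ$ to one coordinate.  For
  $n \in \Gamma$ and $y \in K$, let $f_n(y)$ be the least value of
  $\tau$ on the balls of radius $n$ in $T^\circ$ whose projection
  contains $y$, with a default value if there are none.  Then $f_n$
  takes different values on different balls of radius $n$ in $T'$.  Let
  $m$ be given by Lemma~\ref{constant} for the family $\{f_n\}$.  Every
  ball of radius $n-m-1$ contains a ball of radius $n-1$ on which $f_n$
  is constant, so it cannot have all of its descendants of radius $n$ in
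  $T'$.  Thus $T'$ has dimension $\le 0$.  Apply the case $d = 1$ in
  each coordinate, and take the product of the resulting finite sets.
\end{proof}

\begin{proposition} \label{size}
  Let $T$ be a definable tree of balls of dimension $\le e$, where
  $0 \le e < d$.
  \begin{enumerate}
  \item $T$ has $O(q^{en})$ balls of radius $n$ inside $\Oo^d$.
  \item If there are definable Skolem functions, then there are a
    constant $m$ and a closed definable set $S$ with $\dim(S) \le e$,
    such that every ball in $T$ is $m$-near $S$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Apply Lemma~\ref{few} to the indicator function of $T$.  Let $W$ range
  over the coordinate subspaces of dimension $d-e$.  Say that a deep
  ball $B$ is \emph{transverse} to $W$ if $\bar A(B) \cap \bar W = 0$.
  Every deep ball is transverse to some $W$.

  Let $H$ be a translate of $W$, identified with $K^{d-e}$.  Each ball
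  of $H$ is $C \cap H$ for a unique ball $C$ of the same radius, and we
  give it the label $\sigma(C)$.  Let $D_H$ be the set of non-empty
  traces $B \cap H$, for $B$ transverse to $W$.  The children of any
  member of $D_H$ have distinct labels.  By Proposition~\ref{symmetry},
  the trees $D_H^\uparrow$ have dimension $\le 0$, uniformly in $H$.
  Lemma~\ref{dim-zero} now gives constants $m_0,N$ and sets
  $S_H \subseteq H$ of at most $N$ points, such that every ball in $D_H$
  is $m_0$-near $S_H$.  Put $m = m_0 + w$.  Passing to $w$th ancestors,
  we obtain the following:
  \begin{quote}
    For every $B \in T$ there is $W$ such that $B$ is $m$-near $S_H$ for
    every translate $H$ of $W$ that meets $B$.
  \end{quote}

  For each $W$, there are $q^{en}$ translates which together meet every
  ball of radius $n$ in $\Oo^d$.  At most $Nq^{dm}$ balls of radius $n$
  are $m$-near a given $S_H$.  This proves (1).  With Skolem functions,
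  we can choose $S_H$ definably in $H$.  The union of the $S_H$ is then
  a definable set of dimension at most $e$.  Its closure satisfies (2),
  by Fact~\ref{dimension}.
\end{proof}

\section{Risometry types}
Let $\Xx = (X_1,\ldots,X_r)$ and $\Xx' = (X'_1,\ldots,X'_r)$ be tuples
of subsets of $K^d$.  Say that $(B,\Xx)$ and $(B',\Xx')$ are
\emph{risometric} if some risometry $B \to B'$ takes $X_j \cap B$ onto
$X'_j \cap B'$ for each $j$.  This is an equivalence relation.  We omit
the tuples when they are clear.  Note that a risometry acts on the
children of a ball in the same way as some translation does.  For closed
sets, risometries can be built by back-and-forth.

\begin{lemma} \label{back-forth}
  Let $\Xx$ and $\Xx'$ be tuples of closed sets.  Let $\sim$ be a
  relation between balls of equal radius.  Suppose that whenever
  $B \sim B'$,
  \begin{enumerate}
  \item $B$ meets $X_j$ if and only if $B'$ meets $X'_j$, for each $j$;
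  \item there is $t$ such that $B + t = B'$ and $C \sim C + t$ for every
    child $C$ of $B$.
  \end{enumerate}
  Then $B \sim B'$ implies that $(B,\Xx)$ and $(B',\Xx')$ are
  risometric.  Conversely, the relation of being risometric satisfies
  (1) and (2).
\end{lemma}
\begin{proof}
  Using (2) recursively, match the descendants of $B$ with related
  descendants of $B'$.  By completeness of $K$, this induces a bijection
  $\phi : B \to B'$.  If $v(x-y) = n$, then $x$ and $y$ lie in two
  children of one ball of radius $n$, and these children are moved by
  the same translation.  So $\phi(x) - \phi(y) \equiv x - y$ modulo
  $\pi^{n+1}$, and $\phi$ is a risometry.  A point lies in a closed set
  exactly when all the balls around it meet the set.  So $\phi$ respects
  the tuples, by (1).  The converse is clear.
\end{proof}

\begin{theorem} \label{labels}
  Let $\{\Xx_b\}_{b \in Z}$ be a definable family of tuples of closed
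  subsets of $K^d$.  There is a definable family of labellings
  $\lambda_b$ with the following property.  If $B$ and $B'$ have the
  same radius and $\lambda_b(B) = \lambda_{b'}(B')$, then $(B,\Xx_b)$
  and $(B',\Xx_{b'})$ are risometric.
\end{theorem}
\begin{proof}
  We hide the parameters: $B$ is always considered with $\Xx_b$, and
  $B'$ with $\Xx_{b'}$.  Say that a labelling is \emph{complete outside}
  a tree of balls $T$ if it has the desired property for all $B$ and
  $B'$ that are not in $T$.  We show by downward induction on $e$ that
  some labelling is complete outside some definable tree of dimension
  $\le e$.  For $e = d$, take the tree of all balls.  The case $e = -1$
  is the theorem.

  So suppose that $\lambda$ is complete outside $T$, where $T$ has
  dimension $\le e$ and $e \ge 0$.  Adding information to $\lambda$, we
  may assume that the label of a ball records whether the ball is in
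  $T$, and which of the sets $X_j$ it meets.  Choose $w$ as in
  Lemma~\ref{few}, and use the notation of Section~\ref{sec-patterns}.
  Let $\chi_i(x)$ be the code of the function
  \begin{equation*}
    n \mapsto \pat_n(x), \qquad n \ge i.
  \end{equation*}
  Thus $\chi_i(x)$ determines both $\pat_i(x)$ and $\chi_{i+1}(x)$.  For
  a ball $B$ of radius $i$, let $\mu(B)$ be the code of the set
  $\{\chi_i(x) : x \in B\}$.  Then $\mu$ is a labelling.

  Call a ball $B$ \emph{bad} if it is deep and
  $\bar A(B) \not\subseteq \Sym_\mu(B)$.  Let $T'$ be the tree generated
  by the bad balls.  The following two claims complete the induction.

  \begin{claim}
    $T'$ has dimension $\le e-1$.
  \end{claim}
  \begin{claimproof}
    Let $\nu$ be the labelling $(\mu,\sigma)$.  If $B$ is bad, then
    \begin{equation*}
      \Sym_\nu(B) = \Sym_\mu(B) \cap \bar A(B) \subsetneq \bar A(B).
    \end{equation*}
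    By Lemma~\ref{few}, $\bar A(B)$ has at most $q^e$ elements.  So
    $\Sym_\nu(B)$ has fewer than $q^e$ elements, and contains no
    $k$-subspace of dimension $e$.  Apply Proposition~\ref{symmetry} to
    the set of bad balls.
  \end{claimproof}

  \begin{claim}
    $\mu$ is complete outside $T'$.
  \end{claim}
  \begin{claimproof}
    For balls of the same radius, write $B \sim B'$ if they are
    risometric, or if both are outside $T'$ and $\mu(B) = \mu(B')$.  We
    check the conditions of Lemma~\ref{back-forth}.  We may assume that
    the second alternative holds.  Let $i$ be the common radius.  Choose
    $x \in B$ and $x' \in B'$ with $\pat_i(x) = \pat_i(x')$, and put
    $t = x' - x$.  Translation by $t$ takes the descendants of $B$ of
    depth $w$ to those of $B'$, preserving $\lambda$.  This gives
    condition (1).  It also shows that $B$ is deep if and only if $B'$
    is, and that
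    \begin{equation} \label{shift}
      \pat_i(z) = \pat_i(z+t) \quad \text{for all } z \in B.
    \end{equation}

    Suppose $B$ and $B'$ are not deep.  Then their descendants of depth
    $w$ are outside $T$.  So each such descendant $C$ of $B$ has a
    risometry onto $C + t$ respecting the tuples.  The union of these
    maps agrees with translation by $t$ modulo $\pi^{i+w}$, while points
    in different descendants differ by an element of valuation less than
    $i+w$.  So the union is a risometry $B \to B'$, and condition (2)
    follows.

    Suppose instead that $B$ and $B'$ are deep.  Let $C$ be a child of
    $B$.  Both $C$ and $C+t$ are outside $T'$, so it suffices to show
    that $\mu(C) = \mu(C+t)$.  Let $z \in C$.  As $\mu(B) = \mu(B')$,
    there is $z' \in B'$ with $\chi_i(z') = \chi_i(z)$.  By
    (\ref{shift}), we have $\pat_i(z') = \pat_i(z+t)$.  By
    (\ref{same-pattern}), the child of $B'$ containing $z'$ differs from
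    $C + t$ by an element of $\bar A(B')$.  Since $B'$ is not bad, these
    two children have the same $\mu$-label.  Therefore
    $\chi_{i+1}(z) = \chi_{i+1}(z')$ is a value of $\chi_{i+1}$ on
    $C+t$.  By symmetry, $\chi_{i+1}$ takes the same values on $C$ and
    on $C+t$, as required.
  \end{claimproof}
\end{proof}

\begin{corollary} \label{hardt}
  Let $\{X_b\}_{b \in Z}$ be a definable family of subsets of $\Oo^d$.
  There is a definable map $\lambda : Z \to \Gamma^N$ such that
  $(\Oo^d,X_b)$ and $(\Oo^d,X_{b'})$ are risometric whenever
  $\lambda(b) = \lambda(b')$.
\end{corollary}
\begin{proof}
  Write $X_b$ as a fixed boolean combination of a tuple $\Xx_b$ of
  closed definable sets, and put $\lambda(b) = \lambda_b(\Oo^d)$.
\end{proof}

\section{Stratifications} \label{sec-strat}
Let $\Xx$ be a tuple of closed definable subsets of $K^d$, and let
$\lambda$ be a labelling as in Theorem~\ref{labels}.  For a $k$-subspace
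$\bar V \subseteq k^d$, define
\begin{equation*}
  T_{\bar V} = \{B : \bar V \not\subseteq \Sym_\lambda(B)\}^\uparrow.
\end{equation*}

\begin{lemma} \label{product}
  Let $V$ and $W$ be subspaces of $K^d$ with
  $\bar V \oplus \bar W = k^d$.  Let $B$ be a ball outside $T_{\bar V}$,
  and let $H$ be any translate of $W$ meeting $B$.  Then $(B,\Xx)$ is
  risometric to $(B,\mathcal{Y})$, where $Y_j = (X_j \cap H) + V$.
\end{lemma}
\begin{proof}
  Conjugation by $\mathrm{GL}_d(\Oo)$ preserves risometries.  So we may
  assume that $V = K^e \times \{0\}$ and
  $H = \{y_0\} \times K^{d-e}$.  The sets $Y_j$ are closed.  For a
  descendant $C$ of $B$, let $C^*$ be the unique translate of $C$ by an
  element of $V$ that meets $H$.  This is again a descendant of $B$.
  Since $B \notin T_{\bar V}$, we have the following:
  \begin{itemize}
  \item[$(\dag)$] If a descendant of $B$ meets $H$, then each of its
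    children $C$ is risometric to $C^*$, with respect to $\Xx$.
  \end{itemize}
  For descendants $C,C'$ of $B$ of equal radius, write $C \sim C'$ if
  $(C,\Xx)$ is risometric to $((C')^*,\Xx)$.  Then $B \sim B$.  We check
  the conditions of Lemma~\ref{back-forth} for $\Xx$ and $\mathcal{Y}$.

  For (1), suppose $(C')^*$ meets $X_j$.  By $(\dag)$, it has a child
  meeting both $X_j$ and $H$.  Repeating this and using closedness, we
  find a point of $X_j \cap H$ in $(C')^*$.  So $C$ meets $X_j$ if and
  only if $(C')^*$ meets $X_j \cap H$, which holds if and only if $C'$
  meets $Y_j$.

  For (2), take $t$ such that $C + t = (C')^*$ and every child $D$ of
  $C$ is risometric to $D + t$.  By $(\dag)$, $D$ is also risometric to
  $(D+t)^*$.  Take $t' \in V$ with $(C')^* + t' = C'$.  Then
  $(D+t+t')^* = (D+t)^*$, and so $D \sim D + t + t'$.
\end{proof}

\begin{proposition} \label{locus}
  For $1 \le e \le d$, let $T^{(e)}$ be the intersection of the trees
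  $T_{\bar V}$ with $\dim(\bar V) = e$.  Then $T^{(e)}$ is a definable
  tree of balls of dimension $\le e-1$, and $\Xx$ is $e$-trivial on
  every ball outside $T^{(e)}$.
\end{proposition}
\begin{proof}
  There are finitely many subspaces $\bar V$, so $T^{(e)}$ is definable.
  By Proposition~\ref{symmetry}, there is a constant $w$ such that no
  $T_{\bar V}$ contains an $L$-disc of depth $w$ with $\bar L = \bar V$.
  If $\dim(L) = e$, then $T^{(e)} \subseteq T_{\bar L}$, and so
  $T^{(e)}$ contains no $L$-disc of depth $w$.  The last assertion
  follows from Lemma~\ref{product}.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{intro-strat})]
  Each definable set is a boolean combination of closed ones, so we may
  assume that the sets in $\Xx$ are closed.  Part (1) follows from
  Proposition~\ref{locus} and Lemma~\ref{dim-zero}.  Part (2) follows
  from Propositions~\ref{locus} and \ref{size}(1).

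  For (3), we choose closed definable sets $Z_{d-1},\ldots,Z_0$ in this
  order.  Suppose that $Z_{d-1},\ldots,Z_e$ have been chosen.
  Propositions~\ref{locus} and \ref{size}(2) give a constant $m_e$ and a
  closed definable set $Z_{e-1}$ of dimension at most $e-1$, such that
  $(\Xx,Z_{d-1},\ldots,Z_e)$ is $e$-trivial on every ball that is
  $m_e$-far from $Z_{e-1}$.  Put $m = \max_e m_e$ and
  $S_e = Z_0 \cup \cdots \cup Z_e$.  Let $B$ be $m$-far from $S_{e-1}$.
  Then $(\Xx,Z_{d-1},\ldots,Z_e)$ is $e$-trivial on $B$, and $B$ is
  disjoint from $Z_0,\ldots,Z_{e-1}$.  The same risometry therefore
  trivializes all the sets $S_j$.
\end{proof}

\section{The trees of definable sets}
In this section, trees are abstract rooted trees, possibly empty.  The
nodes at depth $n$ of a product $\Tt \times \Tt'$ are the pairs of nodes
at depth $n$.  To \emph{attach} a tree at a node means to identify its
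root with that node.  Attaching the empty tree has no effect.

\begin{definition} \label{level}
  Let $\{\Tt_s\}_{s \in P}$ be a family of trees indexed by a Presburger
  set $P \subseteq \Zz^N$.  The family has \emph{level $\le -1$} if
  every $\Tt_s$ is empty.  For $e \ge 0$, it has \emph{level $\le e$} if
  $P$ has a finite partition into Presburger sets, on each of which the
  trees are either all empty or are built as follows.
  \begin{enumerate}
  \item The \emph{skeleton} of $\Tt_s$ is a union of paths
    $\gamma_1,\ldots,\gamma_r$ starting at the root.  The lengths of the
    $\gamma_j$ and of the $\gamma_j \cap \gamma_{j'}$ are Presburger
    functions of $s$, with values in $\Nn \cup \{\infty\}$.
  \item For each $j$, consider the set of pairs $(s,i)$ such that
    $\gamma_j$ has a node at depth $i$ that is not on an earlier path.
    This set is partitioned into finitely many Presburger sets $Q$.
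    Each $Q$ comes with a finite non-empty tree $F$, and with a family
    $\{\Tt^\ell_{s,i}\}_{(s,i) \in Q}$ of level $\le e-1$ for each leaf
    $\ell$ of $F$.
  \item For $(s,i) \in Q$, a copy of $F$ is attached at the
    corresponding node of the skeleton.  Then
    $\Tt(\Oo) \times \Tt^\ell_{s,i}$ is attached at each leaf $\ell$ of
    this copy.
  \end{enumerate}
  A single tree is regarded as a family indexed by a point.
\end{definition}

By induction on $e$, a family of level $\le e$ keeps this property when
it is pulled back along a Presburger map.

\begin{remark} \label{compare}
  In \cite{trees}, lengths are required to be linear functions, and
  along each segment of the skeleton, the sets $Q$ are given by
  congruence conditions on $i$.  Definition~\ref{level} reduces to that
  form by Presburger cell decomposition \cite{cluckers}.  Working
  outwards from the innermost families, decompose each $Q$ into cells
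  over $P$.  Partition $P$ so that the lengths and the cell boundaries
  are linear functions in a fixed order.  Then subdivide the paths at
  the cell boundaries.
\end{remark}

\begin{theorem} \label{tree-main}
  Let $\{X_b\}_{b \in Z}$ be a definable family of subsets of $\Oo^d$,
  each of dimension at most $e$.  There are a family
  $\{\Tt_s\}_{s \in P}$ of level $\le e$ and a definable map
  $s : Z \to P$ such that $\Tt(X_b) \cong \Tt_{s(b)}$ for every $b$.
\end{theorem}
\begin{proof}
  We use induction on $e$, keeping $d$ fixed.  When $e = -1$, all the
  sets are empty.  Suppose $e \ge 0$.  We may assume that the $X_b$ are
  non-empty.  Taking closures changes neither trees nor dimensions, so
  we may also assume that they are closed.

  Apply Proposition~\ref{locus} to $X_b$, and Lemma~\ref{dim-zero} to
  the resulting tree $T^{(1)}$.  We get constants $m$ and $r \ge 1$ such
  that for every $b$, there are points $c_1,\ldots,c_r \in \Oo^d$ with
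  the following property:
  \begin{itemize}
  \item[$(\ast)$] Every ball of $T^{(1)}$ that lies in $\Oo^d$ and has
    radius greater than $m$ is $m$-near $\{c_1,\ldots,c_r\}$.
  \end{itemize}
  (Points outside $\Oo^d$ are irrelevant to $(\ast)$, and can be
  replaced with $0$.)  The condition $(\ast)$ on $(b,c)$ is definable.
  It suffices to construct a definable map $s(b,c)$ on the pairs
  satisfying $(\ast)$, since we can then let $s(b)$ be the least value
  of $s(b,-)$.

  Let $\gamma_j$ be the path in $\Tt(X_b)$ formed by the balls that
  contain $c_j$.  These paths will be the skeleton.  Let $B = B_i(c_j)$
  be a node on it.  Let $F$ be the finite tree consisting of $B$ and the
  nodes of $\Tt(X_b)$ at most $m+1$ steps below $B$ that are not below
  or equal to a child of $B$ on the skeleton.  Because $\Tt(X_b)$ has no
  leaves, either $F = \{B\}$, or all leaves of $F$ are exactly $m+1$
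  steps below $B$.  In the first case we attach the empty tree.

  In the second case, let $C$ be a leaf of $F$.  The $m$th ancestor of
  $C$ meets $X_b$ but is not on the skeleton, so it contains none of the
  points $c_{j'}$.  By $(\ast)$, there is a line
  $\bar V \subseteq k^d$ such that $C \notin T_{\bar V}$.  Choose a
  coordinate hyperplane $W$ with $\bar V \not\subseteq \bar W$.  By
  Fact~\ref{dimension}, all but finitely many translates $H$ of $W$
  satisfy $\dim(X_b \cap H) \le e-1$.  Choose such an $H$ meeting $C$.
  By Lemma~\ref{product}, the part of $\Tt(X_b)$ rooted at $C$ is
  isomorphic to
  \begin{equation*}
    \Tt(\Oo) \times \Tt(X'),
  \end{equation*}
  where $X' \subseteq \Oo^d$ is the image of $X_b \cap C \cap H$ under a
  translation and scaling that takes $C$ onto $\Oo^d$.

  As $b$, $c$, $C$ and all these choices vary, the sets $X'$ form a
  definable family of sets of dimension at most $e-1$.  By induction,
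  their trees are given by a family $\{\Tt'_{s'}\}$ of level $\le e-1$
  and a definable map $s'$.  Let $s'(C)$ be the least value obtained
  from the choices available for $C$.  The part of $\Tt(X_b)$ rooted at
  $C$ is then isomorphic to $\Tt(\Oo) \times \Tt'_{s'(C)}$.

  Use the coordinate $\pi^{-i}(x - c_j)$ modulo $\pi^{m+1}$ to identify
  $F$ with a subtree of one fixed finite tree.  Then $F$ and the values
  $s'(C)$ at its leaves form a tuple from $\Gamma$ which depends
  definably on $(b,c,j,i)$.  Let $s(b,c)$ be the code of this tuple as a
  function of $(j,i)$, together with the lengths of the paths $\gamma_j$
  and of their pairwise intersections.  Let $P$ be the set of values of
  $s(b,c)$.

  The lengths are definable functions of $s \in P$.  The trees $F$ and
  the values $s'(C)$ are definable functions of $(s,j,i)$.  By
  Fact~\ref{presburger}, the set $P$ and all these functions are
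  Presburger.  Partitioning according to $F$, we get data as in
  Definition~\ref{level}.  These data define a family
  $\{\Tt_s\}_{s \in P}$ of level $\le e$, and
  $\Tt(X_b) \cong \Tt_{s(b,c)}$ by construction.
\end{proof}

Taking $Z$ to be a point gives Theorem~\ref{intro-tree}.  By
Remark~\ref{compare}, this includes Conjecture~\ref{conj}.  Finally, we
combine the theorem with Halupczok's converse.

\begin{fact}[{\cite[Theorem~1.2]{trees}}] \label{realize}
  Let $K = \Qq_p$.  Every tree of finite level without leaves is
  isomorphic to $\Tt(Y)$ for some $d'$ and some semialgebraic
  $Y \subseteq \Zz_p^{d'}$.
\end{fact}

\begin{corollary} \label{semialg}
  Let $X \subseteq \Qq_p^d$ be a compact set definable in a $P$-minimal
  expansion of $\Qq_p$.  Then $X$ is isometric to a semialgebraic set.
\end{corollary}
\begin{proof}
  After scaling, we may assume $X \subseteq \Zz_p^d$.  By
  Theorem~\ref{tree-main} and Fact~\ref{realize}, there is a
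  semialgebraic set $Y$ with $\Tt(X) \cong \Tt(Y)$.  The infinite paths
  of these two trees are the points of $X$ and of $\overline Y$, and the
  distance between two points is determined by the depth at which their
  paths separate.  So $X$ is isometric to the semialgebraic set
  $\overline Y$.
\end{proof}

\end{document}
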